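\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\PP}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fI}{\mathfrak I}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Optimal decompositions of the smallest diagonals of hypersurfaces and complete intersections}
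\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $m$-th modified diagonal of a very general hypersurface of degree $d$ and dimension $n$ vanishes exactly when $m\geq\max(n+1,d+1-n)$. We extend Fu's decompositions of the smallest diagonal to a class of smooth complete intersections containing all hypersurfaces and all Calabi-Yau complete intersections, and we show that they are optimal: for a very general member, the number of factors cannot be lowered, and the cycle coming from lines cannot be removed unless there are no lines. The obstruction is a product of logarithmic Hodge classes on covers of hyperplane arrangements.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Products of $m-1$ algebraic cycles on a smooth projective variety $X$ are computed by one correspondence, the smallest diagonal
$$\delta_m:=\{(x,\dots,x)\mid x\in X\}\subset X^m .$$
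An expression of $\delta_m$ through simpler cycles therefore constrains the Chow ring. Such expressions were found for $m=3$ by Gross and Schoen for hyperelliptic curves \cite{GS}, and by Beauville and Voisin for K3 surfaces \cite{BV}. We ask for which $m$ they exist on a complete intersection.

Let $X\subset\PP^{n+r}$ be a smooth complex complete intersection of dimension $n\geq1$ and multidegree $d_1\geq\dots\geq d_r\geq2$. All Chow groups have rational coefficients. Put
$$d:=1+\sum_{\nu=1}^r(d_\nu-1),\qquad k:=d+1-n .$$
Then $K_X=\cO_X(k-3)$, and $d$ is the degree of $X$ when $r=1$. Let $h$ be the hyperplane class, $h_i:=\pr_i^*h$ and $c_X:=h^n/\deg X$. For $J\subsetneq\{1,\dots,m\}$, let $D_J\in\CH_n(X^m)$ be the exterior product of $c_X$ on each factor in $J$ with the smallest diagonal on the other factors. Finally, consider the $n$-cycle
$$\Gamma:=\bigcup_{\text{lines }l\subset X}l^k\ \subset X^k .$$
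When $X$ is not general, $\Gamma$ is understood as the virtual class defined in \S\ref{sec:lines}. Our starting point is the following theorem, whose case $r=1$, $k=3$ is due to Voisin \cite{V12}.

\begin{thm}[Fu \cite{Fu}]\label{thm:Fu}
Let $X$ be general.
\begin{enumerate}
\item[(i)] If $X$ is Calabi-Yau, then $d_1!\cdots d_r!\,\delta_3-\Gamma$ is the sum of a polynomial in $h_1,h_2,h_3$ and of the images of a polynomial in $h_1,h_2$ under the three diagonal maps $X^2\to X^3$.
\item[(ii)] If $X$ is a hypersurface and $k\geq3$, one of the following holds.
\begin{enumerate}
\item[(a)] For some rational numbers $\lambda_j$ and some polynomial $P$,
$$\delta_k=\frac{(-1)^{k-1}}{d!}\,\Gamma+\sum_{J\neq\emptyset}\lambda_{|J|}D_J+P(h_1,\dots,h_k).$$
\item[(b)] A relation of the same shape, without $\Gamma$, holds in $X^m$ for some $3\leq m<k$.
\end{enumerate}
\end{enumerate}
\end{thm}

This leaves open whether case (b) occurs, whether $\Gamma$ is needed, and what happens for special $X$. We settle these three questions. The answer is simplest for O'Grady's \emph{modified diagonal} \cite{OG},
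$$\gamma_m:=\sum_{J\subsetneq\{1,\dots,m\}}(-1)^{|J|}D_J\in\CH_n(X^m),\qquad m\geq2 .$$

\begin{thm}\label{thmA}
Let $n\geq1$ and $d\geq2$, and let $X\subset\PP^{n+1}$ be a very general hypersurface of degree $d$. Then
$$\gamma_m=0\quad\Longleftrightarrow\quad m\geq\max(n+1,\ d+1-n).$$
The implication from right to left holds for every smooth hypersurface.
\end{thm}

The condition $m\geq n+1$ is necessary already in cohomology \cite{OG}, and it is sufficient for Fano varieties by \cite[Corollary 3.2]{V15}. For plane curves, the corresponding sharp statement on the Beauville components in the Jacobian is due to Colombo and van Geemen \cite{CvG}, Ikeda \cite{Ik} and Voisin \cite{V14}. For surfaces, the non-vanishing of $\gamma_3$ was known for $d\geq7$ \cite{FLV}.

\medskip
Theorem \ref{thmA} is a consequence of two results on complete intersections. Let
$$\fI_m\subset\CH^*(X^m)$$
be the ideal generated by $h_1,\dots,h_m$. Every term in Theorem \ref{thm:Fu}, apart from the smallest diagonal and $\Gamma$, belongs to this ideal. The first result gives decompositions without any genericity assumption.

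\begin{thm}[=Theorem \ref{thm:dec}+Theorem \ref{thm:hyp}]\label{thmB}
Let $X$ be a smooth complete intersection with $k\leq d_r+1$. This holds for all hypersurfaces, and for all Fano or Calabi-Yau complete intersections.
\begin{enumerate}
\item[(i)] If $k\geq1$, then $\Gamma\equiv(-1)^{k-1}d_1!\cdots d_r!\,\delta_k$ modulo $\fI_k$.
\item[(ii)] We have $\delta_m\in\fI_m$ if $m\geq\max(n+1,k)$, and also if $m\geq d\geq3$.
\item[(iii)] Let $X$ be a hypersurface. For $m\geq2$, we have $\delta_m\in\fI_m$ if and only if $\gamma_m$ is a polynomial in the $h_i$. If $k\geq2$, then relation (a) of Theorem \ref{thm:Fu} holds with $\lambda_j=(-1)^{j-1}$.
\end{enumerate}
\end{thm}

For cubic hypersurfaces, the case $m=d=3$ of (ii) is the theorem of Diaz \cite{Di} and of Fu, Laterveer and Vial \cite{FLV}. The second result, which is the main one, goes in the opposite direction.

\begin{thm}[=Theorem \ref{thm:non}]\label{thmC}
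Let $X$ be a very general complete intersection of any multidegree, and let $m\geq2$. Then $\delta_m\notin\fI_m$ as soon as
$$d\geq n+m-\left\lfloor\frac nm\right\rfloor\qquad\text{or}\qquad d_1\geq m^2-m+1 .$$
\end{thm}

The second bound does not depend on the dimension. The first one shows that Theorem \ref{thm:Fu} is optimal in its entire range.

\begin{cor}\label{corD}
Let $X$ be very general, with $2\leq k\leq d_r+1$.
\begin{enumerate}
\item[(i)] We have $\delta_m\notin\fI_m$ for $2\leq m<k$. In particular, case (b) of Theorem \ref{thm:Fu} does not occur.
\item[(ii)] We have $\Gamma\in\fI_k$ if and only if $k>n$, that is, if and only if $X$ contains no line.
\item[(iii)] If $d\geq2n-1$ and $m\geq2$, then $\delta_m\in\fI_m$ if and only if $m\geq\max(n+1,k)$.
\end{enumerate}
Moreover, a very general non-Fano complete intersection, of any multidegree, satisfies $\delta_3\in\fI_3$ if and only if it is an elliptic curve or a K3 surface.
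\end{cor}

Voisin conjectured that $\Gamma$ is a polynomial in the $h_i$ for Calabi-Yau hypersurfaces \cite[Conjecture 3.5]{V12}. By (ii), this fails for Calabi-Yau complete intersections of every multidegree in dimension at least 3, and for all hypersurfaces with $n+2\leq d\leq2n-1$. Thus the corollary contradicts the decomposition asserted for Fano and Calabi-Yau complete intersections in the preprint \cite{Xu}, and for quintic threefolds in the preprint \cite{La}. The argument in \cite{La} applies the Franchetta property to the individual lines of a quintic, which are defined only over a finite cover of the parameter space. We have not examined the proof in \cite{Xu}.

One question is not settled here: the least $m$ with $\delta_m\in\fI_m$ is in general only bounded when $d\leq2n-2$ or $k>d_r+1$. See Remark \ref{rmk:open}.

\medskip
Section 1 proves Theorem \ref{thmB}. It uses the method of collinear points of \cite{V12} and \cite{Fu}; working modulo $\fI_m$ reduces that method to a short recursion. Section 2 proves Theorem \ref{thmC} in three steps.
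\begin{itemize}
\item A relation $\delta_m\in\fI_m$ specializes to the vanishing of $\delta_m$ on smooth affine pieces of degenerate complete intersections.
\item In a family, this vanishing kills the products of $m-1$ logarithmic Hodge classes vanishing on the horizontal boundary, even along a degenerate fibre.
\item We find a non-zero product on a pencil whose total space is a Kummer cover of a family of hyperplane arrangements.
\end{itemize}
Testing rational equivalence by forms on a total space goes back to Mumford \cite{Mu} and to Bloch and Srinivas \cite{BS}. For plane curves, infinitesimal invariants of a family of cyclic covers were used in \cite{Ik} and \cite{V14}. Our treatment of the covers is modelled on that of Esnault and Viehweg \cite{EV}.

\section{Higher powers of smooth complete intersections}

In this section $X$ is any smooth complete intersection. It is the zero scheme of a section $f$ of $\cE:=\bigoplus_\nu\cO(d_\nu)$ on $\PP:=\PP^{n+r}$. The sign $\equiv$ denotes congruence modulo the $h_i$.

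For a section $s$ of a vector bundle, $\Z(s)$ denotes the localized top Chern class, which sends cycles to classes on the zero scheme of $s$. We use two standard properties \cite[\S14.1]{Ful}. First, it is multiplicative in exact sequences of bundles. Second, suppose that $s=es'$ is a section of a bundle $\mathcal F$ of rank $r$, where $e$ is the equation of a divisor $E$. Then the residual formula
\begin{equation}\label{eq:res}
\Z(s)\cap\alpha=\Z(s')\cap\alpha+\sum_{a=1}^r(-1)^{a-1}c_{r-a}(\mathcal F)\,E^{a-1}\cap(E\cdot\alpha)
\end{equation}
holds on the zero scheme of $s$. For a subvariety contained in $E$, this is the usual formula for $c_r(\mathcal F(-E))$.

\subsection{Collinear points}

Let $G$ be the Grassmannian of lines in $\PP$, let $\cS$ be its tautological subbundle, and put $g:=c_1(\cS^\vee)$. Let $\rho_m:L_m\to G$ be the $m$-th fibre power of the universal line, with its evaluation map $\ev:L_m\to\PP^m$. Let $E_{ij}\subset L_m$ be the divisor $x_i=x_j$. On $L_m$ we have
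\begin{equation}\label{eq:rel}
c_2(\cS^\vee)=h_i(g-h_i)\equiv0,\qquad E_{ij}=h_i+h_j-g\equiv-g .
\end{equation}
By the projection formula, these congruences can be used on any class supported on $\ev^{-1}(X^m)$ in order to compute its image modulo $\fI_m$.

Let $\cJ_m$ be the bundle on $L_m$ whose fibre at $(l,x_1,\dots,x_m)$ consists of the sections of $\cE$ over the divisor $x_1+\dots+x_m$ of $l$. The section of $\cJ_m$ induced by $f$ has a zero scheme $Y_m\subset\ev^{-1}(X^m)$ and a localized top Chern class $z_m\in\CH_*(Y_m)$.

\begin{prop}\label{prop:col}
Let $m\geq1$ and $j\geq0$. In $\CH_*(X^m)$ we have
$$\ev_*(g^jz_m)\equiv\begin{cases}(-1)^{m-1}\big((m-1)!\big)^r\,\delta_m&\text{if $g^jz_m$ has dimension $n$,}\\ 0&\text{if it has dimension less than $n$.}\end{cases}$$
\end{prop}

\begin{proof}
For $m=1$, the class $z_1$ is the fundamental class of the restriction to $X$ of the $\PP^{n+r-1}$-bundle $L_1\to\PP$, and $g$ is a hyperplane class on the fibres. So $\ev_*(g^jz_1)$ is restricted from $\PP$, and equals $[X]$ when its dimension is $n$.

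Let $m\geq2$. Let $p:L_m\to L_{m-1}$ forget the last point, let $\cE_m$ be the pull-back of $\cE$ by the last point, and put $E:=\sum_{i<m}E_{im}$. We have an exact sequence
$$0\to\cE_m(-E)\to\cJ_m\to p^*\cJ_{m-1}\to0 .$$
Over $p^{-1}(Y_{m-1})$, the section of $\cJ_m$ comes from a section $f'$ of $\cE_m(-E)$. It satisfies $f(x_m)=ef'$, where $e$ is the equation of $E$, and $z_m=\Z(f')\cap p^*z_{m-1}$.

Apply \eqref{eq:res} to $\alpha=g^jp^*z_{m-1}$. Modulo $h_m$, only the term $a=r$ of the sum survives. Each $E_{im}$ is a section of $p$, and $E\equiv-(m-1)g$. Writing $\iota_i:X^{m-1}\to X^m$ for the diagonal $x_m=x_i$, we obtain
\begin{equation}\label{eq:rec}
\ev_*\big(\Z(f(x_m))\cap\alpha\big)\equiv\ev_*(g^jz_m)+(m-1)^{r-1}\sum_{i<m}\iota_{i*}\ev_*(g^{j+r-1}z_{m-1}).
\end{equation}
We claim that the left side lies in $\fI_m$. It is the Gysin restriction to $X^m$ of the image of $\alpha$ in $X^{m-1}\times\PP$. Write this image as $\sum_a\beta_a\times h^a$. The terms with $a>0$ restrict into $\fI_m$. Furthermore
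$$\beta_0=\ev_*\big(g^j\,p_*(h_m^{n+r})\,z_{m-1}\big)\equiv\ev_*(g^{j+n+r-1}z_{m-1}).$$
Since $\beta_0\times[X]$ has dimension at most $n$, the class $\beta_0$ has dimension at most $0$. It lies in $\fI_{m-1}$ by induction, which proves the claim.

Now $\iota_{i*}\fI_{m-1}\subset\fI_m$ and $\iota_{i*}\delta_{m-1}=\delta_m$. So \eqref{eq:rec} shows that the coefficient is multiplied by $-(m-1)^r$ when passing from $m-1$ to $m$.
\end{proof}

\subsection{Decomposition of the smallest diagonals}\label{sec:lines}

The scheme of lines $F\subset G$ of $X$ is the zero scheme of a section of $\bigoplus_\nu\Sym^{d_\nu}\cS^\vee$. Let $[F]\in\CH_{n-k}(F)$ be its localized top Chern class. For $m\geq1$ and $j\geq0$, put
$$\Gamma_{m,j}:=\ev_*(g^j\rho_m^*[F])\in\CH_{n-k+m-j}(X^m).$$
When $k\geq1$ we define $\Gamma:=\Gamma_{k,0}$. For general $X$, the scheme $F$ is smooth of dimension $n-k$, and empty if $k>n$ \cite{DM}. So for $k\geq2$ we recover the cycle of the introduction.

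\begin{lemma}\label{lem:lines}
\begin{enumerate}
\item[(i)] If $m\leq d_r+1$ and $j>m-k$, then $\Gamma_{m,j}\equiv0$.
\item[(ii)] If $k\leq d_r+1$ and $m\geq\max(k,1)$, then $\Gamma_{m,m-k}\equiv(-1)^{m-1}d_1!\cdots d_r!\,\delta_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\leq d_r+1$, the restriction map $\rho_m^*\bigoplus_\nu\Sym^{d_\nu}\cS^\vee\to\cJ_m$ is surjective. Its kernel is
$$\mathcal K=\bigoplus_\nu\Sym^{d_\nu-m}\cS^\vee\otimes\cO(mg-h_1-\dots-h_m),$$
where $\Sym^{-1}=0$. Hence $\rho_m^*[F]=c_{\rm top}(\mathcal K)\,z_m$ on $Y_m$. By \eqref{eq:rel}, the Chern roots of the $\nu$-th summand can be taken to be $mg,(m+1)g,\dots,d_\nu g$ modulo the $h_i$. Therefore
$$c_{\rm top}(\mathcal K)\equiv\frac{d_1!\cdots d_r!}{((m-1)!)^r}\;g^{\operatorname{rank}\mathcal K}.$$
Proposition \ref{prop:col} now gives (i), as well as (ii) for $m\leq d_r+1$. For larger $m$ we have $m-k\geq1$, and the congruence $g\equiv-E_{1m}$ gives $\Gamma_{m,m-k}\equiv-\iota_{1*}\Gamma_{m-1,m-1-k}$. We conclude by induction.
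\end{proof}

\begin{thm}\label{thm:dec}
Assume $k\leq d_r+1$. If $k\geq1$, then $\Gamma\equiv(-1)^{k-1}d_1!\cdots d_r!\,\delta_k$. Moreover $\delta_m\in\fI_m$ if $m\geq\max(n+1,k)$, or if $m\geq d\geq3$.
\end{thm}

\begin{proof}
The first statement is Lemma \ref{lem:lines}(ii) with $m=k$. If $m\geq\max(n+1,k)$, then $g^{m-k}[F]=0$ for dimension reasons, and the same lemma gives $\delta_m\in\fI_m$.

Suppose $m\geq d\geq3$. Since $X$ is smooth, the differential of $f$ induces a surjection
$$\ev^*T_\PP/T_{L_1/G}\to\ev^*\cE$$
over $\rho_1^{-1}(F)$. Its kernel has rank $n-1$, so its $n$-th Chern class is zero. In other words, $\rho_1^*[F]$ is killed by the part $R(h,g)$ of degree $n$ of
$$\frac{(1+h)^{n+r+1}}{(1+2h-g)\prod_\nu(1+d_\nu h)} .$$
Modulo $c_2(\cS^\vee)$ we have $h^2=gh$, so $\rho_{1*}R$ is congruent to $(R(g,g)-R(0,g))/g$. Clearly $R(0,g)=g^n$. Let $t_i$ be the complete symmetric function of degree $i$ in $d_1-1,\dots,d_r-1$. From
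$$\frac{(1+g)^{n+r}}{\prod_\nu(1+d_\nu g)}=\sum_{i\geq0}(-1)^it_i\,g^i(1+g)^{n-i}$$
we get $R(g,g)=g^n\sum_{i=0}^n(-1)^it_i$. It follows that
$$\Big(\sum_{i=1}^n(-1)^it_i\Big)\,g^{n-1}[F]\ \in\ c_2(\cS^\vee)\cdot\CH_*(F).$$
As $d\geq3$, we have $0<t_1<t_2<\cdots$, so the coefficient is not zero. Since $m-k\geq n-1$, we deduce $\Gamma_{m,m-k}\equiv0$, and Lemma \ref{lem:lines}(ii) applies again.
\end{proof}

\subsection{The case of hypersurfaces}

For hypersurfaces these congruences can be turned into equalities. Put
$$P_m:=d^{1-m}\sum_{\substack{j_1+\dots+j_m=n\\ j_1,\dots,j_m\geq1}}h_1^{n-j_1}\cdots h_m^{n-j_m}.$$
This class is zero if $m>n$, and it is non-zero in cohomology if $m\leq n$.

\begin{thm}\label{thm:hyp}
Let $X$ be a smooth hypersurface. For $m\geq2$, the following are equivalent: $\delta_m\in\fI_m$; $\gamma_m=P_m$; $\gamma_m$ is a polynomial in the $h_i$. If $k\geq2$, there is a polynomial $P$ such that
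$$\gamma_k=\frac{(-1)^{k-1}}{d!}\,\Gamma+P(h_1,\dots,h_k).$$
\end{thm}

\begin{proof}
For $0\leq j\leq n$ and any smooth variety $T$, define operators on $\CH^*(X\times T)$ by
$$\pi_j(\alpha):=\tfrac1d\,h^{n-j}\times\pr_{T*}(h^j\alpha),\qquad \pi:=1-\pi_0-\dots-\pi_n .$$
Then $\pi$ kills every class $h^a\times\beta$. The class $d\,h\alpha$ is the restriction of the push-forward of $\alpha$ to $\PP\times T$, so it is a sum of such classes. Hence $\pi^{\otimes m}$ kills $\fI_m$.

We have $\gamma_m=(1-\pi_0)^{\otimes m}\delta_m$. Expand this using $1-\pi_0=\pi+\pi_1+\dots+\pi_n$. A term involving both $\pi$ and some $\pi_j$ is an exterior product with a factor $\pi^{\otimes m'}(h_1^a\delta_{m'})$, where $a,m'\geq1$. It therefore vanishes. The terms without $\pi$ add up to $P_m$. Thus
\begin{equation}\label{eq:prim}
\gamma_m=\pi^{\otimes m}\delta_m+P_m .
\end{equation}
Since $\gamma_m\equiv\delta_m$, the three conditions are equivalent.

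Expand $\Gamma=(\pi+\pi_0+\dots+\pi_n)^{\otimes k}\,\Gamma$ in the same way. By \eqref{eq:rel}, a mixed term is zero or has a factor $\pi^{\otimes m'}\Gamma_{m',j}$ with $1\leq m'<k$ and $j\geq0$. This factor vanishes by Lemma \ref{lem:lines}(i). So $\Gamma-\pi^{\otimes k}\Gamma$ is a polynomial in the $h_i$. By Theorem \ref{thm:dec}, $\pi^{\otimes k}\Gamma=(-1)^{k-1}d!\,\pi^{\otimes k}\delta_k$, and \eqref{eq:prim} finishes the proof.
\end{proof}

\begin{rmk}
Regard $\gamma_d=P_d$ as an equality of correspondences from $X^{d-1}$ to $X$. It shows that on any smooth hypersurface of degree $d\geq3$, a product of $d-1$ cycles of positive codimension is a multiple of a power of $h$.
\end{rmk}

\section{Optimality for very general complete intersections}

Fix $n\geq1$ and $m\geq2$. From now on, $X$ is called \emph{very general} if the coefficients of its equations are algebraically independent over $\Q$.

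\subsection{Specialization}

\begin{lemma}\label{lem:spec}
Let $K$ be a field containing $\C$. Let $V$ be an open subset of a subscheme of $\PP^{n+r}_K$ defined by equations $f_1,\dots,f_r$ of degrees $d_1,\dots,d_r$. Assume that $V$ is smooth of pure dimension $n$, that $\cO_V(1)$ is trivial, and that $\delta_m\neq0$ in $\CH_n(V^m)$. Then $\delta_m\notin\fI_m$ for a very general $X$ of this multidegree.
\end{lemma}

\begin{proof}
With rational coefficients, the existence of a relation $\delta_m=\sum h_i\beta_i$ is unaffected by field extensions: one spreads the relation out, restricts it to a closed point and takes the norm. So if such a relation holds for $X$, it holds over any field for any equations with algebraically independent coefficients.

Let $g_\nu$ be forms of degree $d_\nu$ with indeterminate coefficients, and let $K'$ be generated over $K$ by these coefficients. Consider the scheme defined by the $f_\nu+\epsilon g_\nu$ over $K'[\epsilon]_{(\epsilon)}$, and remove the complement of $V_{K'}$ from its closed fibre. The result is smooth over the base by the Jacobian criterion. The relation holds on the $m$-th power of its generic fibre. It specializes \cite[\S20.3]{Ful} to $\delta_m=0$ on $V_{K'}^m$, and this descends to $V^m$, a contradiction.
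\end{proof}

\subsection{A logarithmic obstruction}

\begin{prop}\label{prop:log}
Let $\cX\to S$ be a projective morphism of smooth quasi-projective complex varieties, and let $S^\circ\subset S$ be a dense open subset. Let $E=E_h+E_v$ be a simple normal crossing divisor on $\cX$, where $E_v$ is the reduced preimage of $S\setminus S^\circ$. Assume that $\cV:=\cX\setminus E$ is smooth of relative dimension $n$ over $S^\circ$, and that the smallest diagonal is zero in the Chow group of the $m$-th fibre power $\cV^m_S$. Then, for all
$$\xi_1,\dots,\xi_{m-1}\in H^*\big(\cX,\Omega^*_\cX(\log E)(-E_h)\big),$$
the product $\xi_1\cdots\xi_{m-1}$ is zero in $H^*(\cX,\Omega_\cX^*(\log E))$.
\end{prop}

The forms here are absolute forms on $\cX$. The hypothesis concerns only the fibres over $S^\circ$, but the conclusion holds over all of $S$.

\begin{proof}
Choose a projective resolution $\cW$ of the closure of $\cV_S^m$ in $\cX_S^m$ which is an isomorphism over $\cV^m_S$. We can arrange that $T:=\cW\setminus\cV^m_S$ is a simple normal crossing divisor, and that the closure $\Delta$ of the smallest diagonal is smooth and transversal to the strata of $T$. The projections $p_i:\cW\to\cX$ are proper. They all restrict to the same birational morphism $\rho:\Delta\to\cX$. Put $N:=n(m-1)$.

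Write $T=T'+T''$ with $T'':=p_m^{-1}(E)_{\rm red}$. A component of $T'$ lies in $p_i^{-1}(E)$ for some $i<m$. It does not lie in the set $p_i^{-1}(E_v)=p_m^{-1}(E_v)$, so it lies in $p_i^{-1}(E_h)$. Therefore we have a class
$$\xi:=p_1^*\xi_1\cdots p_{m-1}^*\xi_{m-1}\in H^*\big(\cW,\Omega_\cW^*(\log T)(-T')\big).$$
As sets, $T\cap\Delta=\rho^{-1}(E)=T''\cap\Delta$. By transversality, $T'$ does not meet $\Delta$.

The wedge product is a perfect pairing between $\Omega^*_\cW(\log T)(-T')$ and $\Omega^*_\cW(\log T)(-T'')$ with values in $K_\cW$. Apply Grothendieck duality to the pull-back map
$$p_m^*\,\Omega_\cX^*(\log E)(-E)\to\Omega_\cW^*(\log T)(-T'').$$
This gives a push-forward
$$p_{m*}:H^{b+N}\big(\cW,\Omega_\cW^{a+N}(\log T)(-T')\big)\to H^b\big(\cX,\Omega_\cX^a(\log E)\big).$$
Push-forwards by $\iota:\Delta\hookrightarrow\cW$ and by $\rho$, with source $H^*(\Delta,\Omega^*_\Delta(\log T|_\Delta))$, are defined in the same way. They satisfy $p_{m*}\iota_*=\rho_*$. Let $[\Delta]\in H^N(\cW,\Omega_\cW^N)$ be the cycle class. The projection formula and the birationality of $\rho$ give
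\begin{equation}\label{eq:act}
p_{m*}([\Delta]\cdot\xi)=\rho_*\iota^*\xi=\rho_*\rho^*(\xi_1\cdots\xi_{m-1})=\xi_1\cdots\xi_{m-1}.
\end{equation}

The product $[\Delta]\cdot\xi$ depends only on the image of $[\Delta]$ in $H^N(\cW,\Omega^N_\cW(\log T))$. By the hypothesis and the localization sequence, $\Delta$ is rationally equivalent to a sum of cycles on components $T_j$ of $T$. The Gysin map of $T_j$ is, up to sign, the connecting map of the residue sequence
$$0\to\Omega_\cW^N\to\Omega_\cW^N(\log T_j)\to\Omega_{T_j}^{N-1}\to0 .$$
So the classes of these cycles vanish in $H^N(\cW,\Omega^N_\cW(\log T))$, and the left side of \eqref{eq:act} is zero.
\end{proof}

\subsection{Hyperplane arrangements}

Let $\PP$ now denote $\PP^{n+1}$, with coordinates $x_0,\dots,x_{n+1}$. Consider linear forms
$$\ell_i=\sum_{j=0}^{n+1}b_{ij}x_j\quad(1\leq i\leq m-1),\qquad\text{normalized by } b_{1j}=b_{i0}=1 .$$
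Let $B$ be the space of matrices $(b_{ij})$ for which the hyperplanes $x_j=0$ and $\ell_i=0$ are in general position. It has dimension $(m-2)(n+1)$, and the $b_{ij}$ are invertible on it. Let $\Lambda\subset\PP\times B$ be the union of these hyperplanes. Let $\Lambda_0\subset\PP$ be the divisor $x_0\cdots x_{n+1}(x_0+\dots+x_{n+1})=0$. The maps
$$\phi_i:\PP\times B\to\PP,\qquad(x,b)\mapsto[b_{i0}x_0:\dots:b_{i,n+1}x_{n+1}]$$
satisfy $\phi_i^{-1}(\Lambda_0)\subset\Lambda$ and $\phi_i^*\cO(1)=\cO(1)$.

\begin{lemma}\label{lem:arr}
\begin{enumerate}
\item[(i)] Pull-back of forms is an isomorphism
$$\bigoplus_{i=1}^{m-1}\phi_i^*\Omega^1_\PP(\log\Lambda_0)\xrightarrow{\ \sim\ }\Omega^1_{\PP\times B}(\log\Lambda).$$
\item[(ii)] For $0\leq q\leq n+1$, we have $\Omega_\PP^{n+1-q}(\log\Lambda_0)\simeq\Omega_\PP^q(q+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Both sides are locally free of rank $(m-1)(n+1)$, so it suffices to prove surjectivity. By general position, the target is generated by the forms $d\log b_{ij}$, $d\log(x_j/x_0)$ and $d\log(\ell_i/x_0)$. The image of the $i$-th summand contains $d\log(b_{ij}x_j/x_0)$ and $d\log(\ell_i/x_0)$. Since $b_{1j}=1$, all the generators are in the image.

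(ii) This is well known, see \cite{DK}. A logarithmic vector field has a unique lift $\sum c_jx_j\partial_j$ to the affine cone which is homogeneous of degree zero and kills $\sum x_j$. Hence $T_\PP(-\log\Lambda_0)$ is the kernel of $(x_j):\cO^{n+2}\to\cO(1)$, which is $\Omega^1_\PP(1)$. Take the $q$-th exterior power and tensor with $K_\PP(\Lambda_0)=\cO(1)$.
\end{proof}

By (ii), the powers of the hyperplane class $\eta\in H^1(\PP,\Omega^1_\PP)$ become classes of logarithmic forms once they are multiplied by a section of $\cO(q+1)$. We now construct covers on which there is a suitable section.

\subsection{Pencils on Kummer covers}

Fix positive integers $e,s,c$, an integer $q\geq0$, and vectors $\beta,\mu\in\Z^{n+2}$ with
$$\sum_j\beta_j=e(m-1),\qquad\sum_j\mu_j=e(q+1).$$
Let $w_0,\dots,w_{n+1}$ be coordinates on a second projective space, and put $x_j=w_j^e$. Define
\begin{equation}\label{eq:pencil}
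\cV_0:=\big\{(w,b,\tau)\in\PP^{n+1}\times B\times\Gm\ \big|\ w_0\cdots w_{n+1}\neq0,\ \ \tau^s\,\ell_1(x)\cdots\ell_{m-1}(x)=w^\beta\big\}.
\end{equation}
The map $\psi:(w,b,\tau)\mapsto(x,b)$ makes $\cV_0$ a connected finite \'etale abelian cover of $(\PP\times B)\setminus\Lambda$. Let $V$ be the generic fibre of $\cV_0\to B\times\Gm$. It is smooth of dimension $n$ over $\C(B)(\tau)$.

Consider the section $\sigma:=\tau^{-c}w^\mu$ of $\psi^*\cO(q+1)$. We have
\begin{equation}\label{eq:powers}
\tau^{es}=\frac{x^\beta}{(\ell_1\cdots\ell_{m-1})^e},\qquad\sigma^{es}=(\ell_1\cdots\ell_{m-1})^{ec}\,x^{s\mu-c\beta}.
\end{equation}
So on any normal model over $\PP\times B$, the divisor of $\sigma$ is the pull-back of the $\Q$-divisor
$$A:=\frac cs\sum_i\{\ell_i=0\}+\sum_j\alpha_j\{x_j=0\},\qquad\alpha_j:=\frac{s\mu_j-c\beta_j}{es}.$$

\begin{prop}\label{prop:pencil}
Assume that
\begin{enumerate}
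\item[(1)] $(m-1)q\leq n$;
\item[(2)] all coefficients of $A$ lie in the interval $[0,\frac1{m-1})$;
\item[(3)] $\alpha_0=0$, and $\beta_j>0$ for every $j$ such that $\alpha_j=0$.
\end{enumerate}
Then $\delta_m\neq0$ in $\CH_n(V^m)$.
\end{prop}

\begin{proof}
Suppose that $\delta_m=0$. Then there is a dense open subset $S^\circ\subset B\times\Gm$ over which $\cV_0$ is smooth and the relative smallest diagonal is zero.

\emph{Step 1: the model.} The normalization of $\PP\times B$ in $\cV_0$ is a toroidal embedding, and $\dv(\tau)$ is supported on its boundary. By toroidal resolution \cite[Chapter II]{KKMS}, it has a projective toroidal modification $\overline\cX$ with the following properties: $\overline\cX$ is smooth, $\overline E:=\overline\cX\setminus\cV_0$ has simple normal crossings, and $\tau$ extends to a morphism $\overline\cX\to\PP^1$. The extended map $\psi:\overline\cX\to\PP\times B$ is logarithmically \'etale, that is,
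\begin{equation}\label{eq:etale}
\Omega^1_{\overline\cX}(\log\overline E)=\psi^*\Omega^1_{\PP\times B}(\log\Lambda).
\end{equation}

Let $S\subset B\times\mathbf A^1$ be the complement of the closure of $(B\times\Gm)\setminus S^\circ$. It contains the general point of $B\times\{0\}$, and $S\setminus S^\circ=S\cap\{\tau=0\}$. Let $\cX\subset\overline\cX$ be the preimage of $S$. Write $\overline E\cap\cX=E=E_h+E_v$, with $E_v=\{\tau=0\}_{\rm red}$. The hypotheses of Proposition \ref{prop:log} are satisfied.

\emph{Step 2: the classes.} The section $\sigma$ is regular on $\cX$, since $A\geq0$. We claim that it vanishes on $E_h$. Consider a component of $E$ on which $\sigma$ is not identically zero. Its image under $\psi$ lies in at least one component of $\Lambda$, and only in components $\{x_j=0\}$ with $\alpha_j=0$. By (3) and \eqref{eq:powers}, $\tau$ vanishes on it. So it belongs to $E_v$, which proves the claim.

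Put $\mathcal F_i:=\psi^*\phi_i^*\big(\Omega_\PP^q(q+1)\big)$. Pull back $\eta^q\in H^q(\PP,\Omega^q_\PP)$ as a class in coherent cohomology, and define
$$\xi_i:=\sigma\cdot\psi^*\phi_i^*\eta^q\in H^q\big(\cX,\mathcal F_i(-E_h)\big).$$
By Lemma \ref{lem:arr}(ii) and pull-back of forms, $\xi_i$ gives a class in $H^q(\cX,\Omega_\cX^{n+1-q}(\log E)(-E_h))$. By Lemma \ref{lem:arr}(i) and \eqref{eq:etale}, the wedge product identifies $\mathcal F_1\otimes\dots\otimes\mathcal F_{m-1}$ with a \emph{direct summand} of $\Omega_\cX^*(\log E)$. Put $Q:=(m-1)q$. Proposition \ref{prop:log} thus implies
\begin{equation}\label{eq:zero}
\xi_1\otimes\dots\otimes\xi_{m-1}=0\quad\text{in } H^Q(\cX,\mathcal F_1\otimes\dots\otimes\mathcal F_{m-1}).
\end{equation}

\emph{Step 3: restriction to the degenerate fibre.} Let $H\simeq\PP^n$ be the hyperplane $x_0=0$. Choose a component of $\overline E$ dominating $H\times B$. The function $\tau$ vanishes on it, because $\beta_0>0$. Let $Y$ be a connected component of its fibre over a general $b\in B$. Then $Y$ is a smooth projective variety, and $Y\subset\cX$ since $(b,0)\in S$. The map $\psi:Y\to H$ is surjective and generically finite. Since $\alpha_0=0$, the section $\sigma|_Y$ is non-zero, with divisor $\psi^*A_H$, where $A_H$ is the restriction of $A$ to $H\times\{b\}$.

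Each $\phi_i$ embeds $H\times\{b\}$ linearly in $\PP$. The induced map $\phi_i^*\Omega_\PP^q\to\Omega^q_H$ therefore sends $\phi_i^*\eta^q$ to $\eta^q$. Restrict \eqref{eq:zero} to $Y$, apply these maps, and take the wedge product in $\psi^*\Omega_H^*$. Then multiply by $\psi^*\eta^{n-Q}$, which makes sense by (1). With $M:=\cO_H((m-1)(q+1))$, we obtain
\begin{equation}\label{eq:top}
\sigma^{m-1}\cdot\psi^*\eta^n=0\quad\text{in } H^n\big(Y,\psi^*(K_H\otimes M)\big).
\end{equation}

Division by $\sigma^{m-1}$, followed by pull-back of $n$-forms, is a rational map of line bundles $\psi^*(K_H\otimes M)\dashrightarrow K_Y$. Its divisor is $K_{Y/H}-(m-1)\psi^*A_H$. By (2), the divisor $(m-1)A_H$ has simple normal crossing support and coefficients in $[0,1)$. So the pair $(H,(m-1)A_H)$ is Kawamata log terminal, and all coefficients of $K_{Y/H}-(m-1)\psi^*A_H$ are greater than $-1$. They are integers, so the map is regular. It sends the class \eqref{eq:top} to the $n$-th power of $c_1(\psi^*\cO_H(1))$ in $H^n(Y,K_Y)$. This power is non-zero, because $\psi$ has positive degree. We have reached a contradiction.
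\end{proof}

\subsection{Proofs of the main results}

\begin{thm}\label{thm:non}
Let $X$ be a very general complete intersection. If $d\geq n+m-\lfloor n/m\rfloor$, or if $d_1\geq m^2-m+1$, then $\delta_m\notin\fI_m$.
\end{thm}

\begin{proof}
In both cases we take $q:=\lfloor n/m\rfloor$, so that condition (1) of Proposition \ref{prop:pencil} holds. We shall choose the other data to satisfy (2) and (3), and then realize $V$ as in Lemma \ref{lem:spec}.

\emph{First case.} Put $d_0:=n+m-q\leq d$, and take
$$e=c=1,\qquad s=\lceil d_0/(q+1)\rceil .$$
Since $n\geq qm$, we have $d_0\geq(q+1)(m-1)+1$, and hence $s\geq m$. Choose $\beta_0,\dots,\beta_q\in\{s-1,s\}$ with sum $d_0$ and with $\beta_0=s$. Put $\beta_j=-1$ for $j>q$. Put $\mu_j=1$ for $j\leq q$ and $\mu_j=0$ for $j>q$. Then $\sum\beta_j=d_0-(n+1-q)=m-1$ and $\sum\mu_j=q+1$. We have $\alpha_j=0$ when $\beta_j=s$, and all other coefficients of $A$ equal $1/s$. So (2) and (3) hold.

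The equation of $V$ is
$$\tau^s\,\ell_1\cdots\ell_{m-1}\,x_{q+1}\cdots x_{n+1}=x_0^{\beta_0}\cdots x_q^{\beta_q}.$$
After multiplication by $x_0^{d-d_0}$ it reads $u_1\cdots u_d=v_1\cdots v_d$, with linear forms $u_a,v_a$. The variety $V$ is the part of this hypersurface where none of these forms vanishes. Partition $\{2,\dots,d\}$ into sets $C_1,\dots,C_r$ with $|C_\nu|=d_\nu-1$. Introduce new coordinates $y_1,\dots,y_{r-1}$, and put $y_0:=u_1$ and $y_r:=v_1$. In $\PP^{n+r}$, consider the equations
$$y_{\nu-1}\prod_{a\in C_\nu}u_a=y_\nu\prod_{a\in C_\nu}v_a\qquad(1\leq\nu\leq r),$$
of degrees $d_1,\dots,d_r$. On the open set where no $u_a$ or $v_a$ vanishes, the first $r-1$ equations determine $y_1,\dots,y_{r-1}$, and the last one becomes the equation of $V$. So this open set is isomorphic to $V$, and $\cO(1)$ is trivial on it. We conclude by Proposition \ref{prop:pencil} and Lemma \ref{lem:spec}.

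\emph{Second case.} Take
$$e=m,\qquad s=m^2-m+1,\qquad c=m(q+1)-n,$$
$$\beta=(s,-1,0,\dots,0),\qquad\mu=(c,0,1,\dots,1).$$
Then $1\leq c\leq m$, $\sum\beta_j=m(m-1)$ and $\sum\mu_j=m(q+1)$. The coefficients of $A$ are
$$\frac cs\leq\frac ms<\frac1{m-1},\qquad\alpha_0=0,\qquad\alpha_1=\frac c{ms},\qquad\alpha_j=\frac1m\quad(j\geq2).$$
So (2) and (3) hold. Now $V$ is the open subset $w_0\cdots w_{n+1}\neq0$ of the hypersurface
$$\tau^s\,w_1\prod_{i=1}^{m-1}\ell_i(w_0^m,\dots,w_{n+1}^m)=w_0^s,$$
of degree $s\leq d_1$. Multiply this equation by $w_0^{d_1-s}$, and add the equations $y_{\nu-1}w_0^{d_\nu-1}=0$ for $2\leq\nu\leq r$. This realizes $V$ as in Lemma \ref{lem:spec}, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $m\geq\max(n+1,k)$, Theorems \ref{thm:dec} and \ref{thm:hyp} give $\gamma_m=P_m=0$ for every smooth $X$. Conversely, let $X$ be very general with $\gamma_m=0$. By Theorem \ref{thm:hyp}, we have $P_m=0$ and $\delta_m\in\fI_m$. The first fact gives $m\geq n+1$. By Theorem \ref{thm:non}, the second gives $d<n+m$, that is, $m\geq k$.
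\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Recall that $d=n+k-1$. Whatever the multidegree, the first inequality of Theorem \ref{thm:non} holds if $m<k$, and it holds if $m=k\leq n$. This proves (i).

If $k\leq n$, then $\delta_k\notin\fI_k$, so $\Gamma\notin\fI_k$ by Theorem \ref{thm:dec}. In particular $X$ contains a line. If $k>n$, there is no line and $\Gamma=0$. This proves (ii).

In (iii) we have $k\geq n$. So every $m$ with $2\leq m<\max(n+1,k)$ satisfies $m<k$ or $m=k=n$, and Theorem \ref{thm:non} applies. Larger $m$ are covered by Theorem \ref{thm:dec}.

Finally, let $X$ be non-Fano, that is, $k\geq3$. Then $\delta_3\notin\fI_3$ if $k\geq4$, or if $k=3\leq n$. In the remaining case $k=3$ and $n\leq2$, Theorem \ref{thm:dec} gives $\delta_3\in\fI_3$.
\end{proof}

\begin{rmk}\label{rmk:open}
For a very general hypersurface of degree $d\geq3$, let $m_0$ be the least $m\geq2$ such that $\gamma_m$ is a polynomial in the $h_i$. We have shown that $m_0=\max(n+1,d+1-n)$ for $d\geq2n-1$. For $d\leq2n-2$, our results give
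$$\max\big(d+2-n,\ \lfloor\sqrt d\rfloor+1\big)\leq m_0\leq\min(d,n+1).$$
We do not know whether the upper bound is always attained. For complete intersections with $k>d_r+1$, we obtain only the non-vanishing statement of Theorem \ref{thm:non}.
\end{rmk}

\end{document}
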